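\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate,geometry}

\newtheorem{The}{Theorem}[subsection]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}

\def\Proof{\noindent{\it Proof.} }
\def\Eproof{\hfill ///\medskip}
\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}\def\CC{{\mathbb C}}\def\OO{{\cal O}}
\def\KK{{\mathbf K}}\def\cc{{\mathbf c}}
\def\cor{{\rm cor}\,}\def\Hom{{\rm Hom}}\def\Gal{{\rm Gal}}\def\an{{\rm an}}

\begin{document}

\title{The stable reductions of the $p$-covers of a $p$-adic curve determine the curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lehr and Matignon located the new components in the stable reduction of a $p$-cyclic cover of the line with equidistant branch locus. We study all towers of $p$-cyclic \'etale covers of an arbitrary hyperbolic curve over $\CC_p$. We show that they produce components of positive genus above every disc, so that resolution of nonsingularities holds with $p$-groups alone. We also show that these reductions determine the curve. An isomorphism of geometric pro-$p$ fundamental groups comes from a semilinear isomorphism of curves if it respects the dual graphs, or the differents along one component, or the decomposition groups of the small discs around one point.
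\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Throughout, $K$ is an algebraically closed field of characteristic $0$, complete for a real valuation $v$ with $v(p)=1$. The prime $p$ is arbitrary, and the main example is $K=\CC_p$. We fix compatible primitive $p^n$-th roots of unity $\zeta_n\in K$. A {\it $p$-cover} is a connected finite \'etale cover whose Galois closure has $p$-power degree. For a hyperbolic curve $X/K$ we write $\tilde X$ for its universal pro-$p$ cover and $\pi$ for the Galois group. An open subgroup $N\subset\pi$ defines a $p$-cover $X_N$, with smooth compactification $\bar X_N$.

The group $\pi$ depends only on the genus and the number of cusps. The stable reduction of $X_N$, on the other hand, depends on $X$ in a way that is hard to predict, and Coleman [Co 2] asked for a method of computing such reductions. When $X$ has good reduction, Raynaud [Ra] showed that the dual graph is a tree. For one $p$-cyclic cover of the line with equidistant branch locus, Lehr [Le] and Matignon [Ma] found the new components of positive genus: they lie above discs centred at zeros of an explicit polynomial. Two questions arise when $N$ varies. Where can the new components lie? How much of $X$ do the reductions remember?

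The first question is that of {\it resolution of nonsingularities}. For curves over $\overline\QQ_p$ and arbitrary finite \'etale covers, Tamagawa [Ta] produced a component above any closed point of the stable reduction. Lepage [Lep 1] produced one above any disc of a Mumford curve over $\overline\QQ_p$, and Mochizuki and Tsujimura [Mo-Ts] did so for every hyperbolic curve over $\overline\QQ_p$. Lepage's argument rests on topological covers and can be run with $p$-groups. For curves with good reduction, the proofs I know use a second prime. A partial pro-$p$ result is in [Mo 3], and covers with prescribed splitting outside given discs are constructed in [OA]. To my knowledge the pro-$p$ question was open even for $\PP^1-\{0,1,\infty\}$.

On the second question, Mochizuki [Mo 2] recovers a curve over a $p$-adic field from $\pi$ together with the Galois action. Without Galois action, punctured Tate curves [Lep 1] and curves of genus $0$ [Ts] over $\overline\QQ_p$ have been recovered from the much larger tempered fundamental group.

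We answer both questions for all hyperbolic curves $X,X'$ over $\CC_p$.
\begin{enumerate}[-]
\item Above every disc of $X$, the stable reduction of some Galois $p$-cover has a component of positive genus (Theorem \ref{rns}).
\item An isomorphism $\pi\to\pi'$ is induced by an isomorphism $X\to X'$, semilinear over an element of $\Gal(\overline\QQ_p/\QQ_p)$, as soon as it respects any one of the following:
the decomposition groups of the small discs around one point (Theorem \ref{global});
the dual graphs of the stable reductions (Theorem \ref{graphs});
the differents along one component of a model (Theorem \ref{different}).
\end{enumerate}
The last statement is a geometric analogue of the theorems of Mochizuki [Mo 1] and Abrashkin [Ab] that recover a local field from its filtered Galois group.

Here is the plan. Part 1 collects facts on $\mu_p$-torsors. In Part 2 we attach power series in characteristic $p$ to a tower of covers of a disc, by an adaptation of Coleman series and of the field of norms ([Co 1], [Wi]). Decomposition groups give direct access only to the sizes of {\it linear} combinations of the values of these series. The main new step, Proposition \ref{mult}, uses composita of $p$-cyclic covers to reach {\it products} as well. The idea of realizing polynomials as values of logarithmic forms appears, with a different construction, in Lepage's treatment of Tate curves. In Part 3 we recover the ground field and then the tower, and deduce the theorems. Part 4 gives examples.

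\section{Generalities}

Analytic spaces are those of Berkovich, and closed discs have radius in $|K^*|$. We write $a\equiv b \bmod p^\beta$ for $v(a-b)\ge\beta$.

\subsection{$\mu_p$-torsors at a point of type 2}

Let $L={\cal H}(\xi)$ be the completed residue field of a point of type 2 on a smooth curve over $K$. By the stability theorem of Grauert and Remmert (see [Te], \S6.3), the degree of a finite extension of $L$ equals its residual degree. We call $T\in\OO_L$ a {\it parameter} if $\bar T\notin\bar L^p$. Then $L$ is finite and unramified over the completion of $K(T)$. Hence $d/dT$ preserves $\OO_L$, and the valuation $v_L(g\,dT):=v(g)$ on forms does not depend on $T$. Moreover every $f\in\OO_L$ is congruent modulo $p$ to a sum $\sum_{0\le i<p}h_i^pT^i$. Differentiating this sum gives, for $f\in L^*$ and $0<\beta\le1$,
\begin{equation}\label{approx}
v_L(d\log f)\ge\beta\ \Longrightarrow\ f=h^p(1+g)\ \hbox{ with } v(g)\ge\beta .
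\end{equation}
If $v_L(d\log f)=\beta<1$, then $g=b^pT'$ with $b\in K$, $v(b)=\beta/p$ and $T'$ a parameter.

The {\it different} of a finite extension $L'/L$ is $\delta(L'/L)=v_{L'}(\omega)-v_L(\omega)$, for any form $\omega\ne0$ on $L$. Suppose that $L'/L$ is Galois with inertia group $I$, and let $S$ be a parameter of $L'$. Then $\OO_{L'}=\OO_{L'^I}[S]$, and the minimal polynomial of $S$ reduces to $Z^{|I|}-\bar T$ for a parameter $T$ of $L'^I$. This gives the usual formulas
\begin{equation}\label{diff}
\delta(L'/L)=\sum_{1\ne g\in I}v(gS-S),\qquad v(gS-S)=\min_{W\in\OO_{L'}}v(gW-W)\quad(g\in I).
\end{equation}
The next proposition is a form of the classical degeneration of $\mu_p$-torsors ([Ma], \S1.1).

\begin{Pro}\label{step}.--- Let $f\in L^*$, $\alpha=v_L(d\log f)$, $L'=L(f^{1/p})$ and $\delta=\delta(L'/L)$.
\begin{enumerate}[i)]
\item If $\alpha\ge1$, then $\delta\le1/p$.
\item If $\alpha<1$, then $[L':L]=p$ and $\delta=1-\alpha+\alpha/p$. There are parameters $T$ of $L$ and $S$ of $L'$ such that, for all $F\in L'^*$,
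$$\Big(\frac{d\log F}{dS}\Big)^p\equiv\frac{d\log N_{L'/L}(F)}{dT}\mod p^{\delta}.$$
Moreover $v(N_{L'/L}(1+h)-1)\ge v(h)+\min(v(h),1/p)$ whenever $v(h)>0$.
\end{enumerate}
\end{Pro}

\Proof i) By (\ref{approx}) we may assume $f\equiv1\bmod p$. Then $W=(f^{1/p}-1)/p^{1/p}$ is integral, and $v(gW-W)=\frac1{p(p-1)}$ for $g\ne1$ in $\Gal(L'/L)$. Apply (\ref{diff}).

ii) If $\alpha=0$ we may assume that $f=T$ is a parameter, and we put $S=T^{1/p}$. Otherwise we may assume $f=1+b^pT$, and we put $f^{1/p}=1+bS$. Let $\delta_0=1-\alpha+\alpha/p$, so that $\delta_0>1/p$. In both cases $S$ is a root of a monic polynomial congruent to $Z^p-T$ modulo $p^{\delta_0}$, and $v(dT/dS)=\delta_0$. Thus $S$ is a parameter, $\delta=\delta_0$, and
$$\OO_{L'}/p^\delta=(\OO_L/p^\delta)[S]/(S^p-T).$$
In this algebra $F=\sum_{i<p}F_iS^i$ has characteristic polynomial $Z^p-\sum F_i^pT^i$. Writing $h=aF$ with $a\in K$ and $v(F)=0$ gives the estimate for $N(1+h)$. For the congruence we may assume that $F$ is a unit. Then, modulo $p^\delta$, we have $N(F)\equiv F^p$ and
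$$dN(F)/dT\equiv\sum iF_i^pT^{i-1}\equiv(dF/dS)^p.$$
\Eproof

\subsection{$p$-covers of a disc}

The three lemmas below are well known; compare [Ra] and [Lep 2], \S4.

\begin{Lem}\label{shilov}.--- A $\mu_p$-torsor over a closed disc that splits at the boundary point is trivial. Hence a $p$-cover $V$ of a closed disc has exactly one point above the boundary point, and this point defines the supremum norm on $\OO(V)$.
\end{Lem}

\Proof The torsor splits outside finitely many smaller closed discs. It therefore extends to $\PP^1$, and so is trivial. Consequently, in a Galois $p$-cover, the decomposition group of the boundary point lies in no maximal subgroup. \Eproof

\begin{Lem}\label{genus0}.--- Let $V'$ be a connected $\mu_p$-torsor over a closed disc $V$. If $V'$ has no point of type 2 and positive genus, then $V'$ is a closed disc.
\end{Lem}

\Proof By Lemma \ref{shilov}, the points of $V$ with a single preimage form a subtree containing the boundary point, and the torsor is trivial outside it. So $V'$ has no loop. By [vdP] we can complete $V'$ to a projective curve by attaching open discs at its unique boundary point. This curve has genus $0$. Hence $V'$ is $\PP^1$ minus finitely many residue classes, which $\mu_p$ permutes transitively.

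If $\mu_p$ acts trivially on the reduction, only one class is missing. Otherwise a generator $g$ fixes exactly one residue class. On that class, with coordinate $S$, the series $gS-S$ would have non-zero reduction vanishing at the origin, and hence a zero, if the class lay in $V'$. The action is free, so this class is missing, and by transitivity it is the only one. \Eproof

We say that the subdisc $v(z-z(x))\ge u$ of a unit disc with coordinate $z$ has {\it depth} $u$.

\begin{Lem}\label{herbrand}.--- Let $U'\to U$ be a finite \'etale Galois cover with group $\Gamma$, where $U$ and $U'$ are both closed or both open unit discs. Let $S$ be a coordinate on $U'$. Then $i(g)=v(gS-S)$ is constant on $U'$ for each $g\in\Gamma$. Every subdisc of $U'$ of depth $s>0$ has stabilizer $\{g: i(g)\ge s\}$, and is a component of the preimage of a subdisc of $U$ of depth $\sum_{g\in\Gamma}\min(s,i(g))$.
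\end{Lem}

\Proof For $g\ne1$ the function $gS-S$ has no zero. For $x'\in U'(K)$, the function $\prod_g(gS-S(x'))$ is invariant and of degree $|\Gamma|$, so it is a coordinate on $U$. At the boundary of the disc of depth $s$ around $x'$, its factors have valuations $\min(s,i(g))$. \Eproof

\subsection{The differential form of a $\ZZ_p$-torsor}\label{forms}

By a {\it character} we mean a continuous homomorphism to $\ZZ_p$. Let $V$ be a $p$-cover of a closed disc $E$ with coordinate $z$, and let $c$ be a character of $\pi_1(V)$. Choose Kummer generators $f_m\in\OO(V)-\{0\}$, so that $g(f_m^{1/p^m})=\zeta_m^{c(g)}f_m^{1/p^m}$. Since $f_{m+1}/f_m$ is a $p^m$-th power, the forms $d\log f_m$ converge at every point of type 2.

The limit is a holomorphic form $\omega_c$ on $V$. Indeed, for $h\in\OO(V)$ the form ${\rm Tr}_{V/E}(h\,d\log f_m)$ has simple poles, with residues of valuation at least $m+v(h)$. Its polar part therefore tends to $0$ at every point of type 2, and its holomorphic part converges in $\OO(E)\,dz$. One concludes because the trace pairing is perfect.

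The map $c\mapsto\omega_c$ is $\ZZ_p$-linear and functorial, and at a point of type 2 with field $L$ we have
\begin{equation}\label{modp}
v_L(\omega_c)\ge0,\qquad v_L(\omega_c-d\log f_1)\ge1 .
\end{equation}
On a disc around a point $x$ we can take for $f_m$ units with $f_m(x)=1$. On any smaller disc they converge to a unit $f_c$, which is a Kummer generator for every $m$, and $\omega_c=d\log f_c$.

On an algebraic curve $Y$, the map $c\mapsto\omega_c$ is the Hodge--Tate map ([Lep 2], \S1). Near a cusp, $c$ is the sum of an unramified character and a multiple of the Kummer character of a coordinate. So $\omega_c$ has at most simple poles, and is algebraic. We use the following consequence of the Hodge--Tate sequence ([Sc 2], Theorem 3.20 and Lemma 3.24).

\smallskip\noindent
(HT) {\it If $Y$ is projective, the forms $\omega_c$ span $H^0(Y,\Omega^1)$ over $K$.}

\subsection{Free quotients}\label{groups}

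Call $G$ a {\it curve group} if it is the pro-$p$ fundamental group of a hyperbolic curve over $K$. A closed subgroup $N$ of $G$ is then either a free pro-$p$ group or a pro-$p$ surface group of genus $\ge2$. In both cases, $\Hom(N,\ZZ_p)\to H^1(N,\FF_p)$ is onto, and restriction to any proper closed subgroup kills $H^2(N,\FF_p)$. If $F$ is free and $F'\subset F$ is open, the corestriction $\Hom(F',\ZZ_p)\to\Hom(F,\ZZ_p)$ is onto, since it is onto modulo $p$.

\begin{Lem}\label{free}.--- Let $e,d_1,\dots,d_r$ be characters of a closed subgroup $N$ of a curve group. Suppose that $e$ is surjective and that all their cup products vanish modulo $p$. After changing the $d_i$ by multiples of $p$, they all factor through one free quotient of $N$.
\end{Lem}

\Proof We may assume that $N$ is a surface group of genus $g$. There is a symplectic basis of $\Hom(N,\ZZ_p)$ whose first half begins with $e$ and spans the $d_i$ modulo $p$. The image of ${\rm Aut}(N)$ in $GL_{2g}(\ZZ_p)$ is closed and contains $Sp_{2g}(\ZZ)$, hence contains $Sp_{2g}(\ZZ_p)$. So this basis is dual to a system of standard generators $a_1,\dots,a_g,b_1,\dots,b_g$. Take the quotient by the $b_j$. \Eproof

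\section{The series of a tower}

\subsection{Definition}

\begin{Def}.--- {\rm A {\it tower} with pro-$p$ group $G$ is a continuous homomorphism $\rho:\pi_1(E_0,x)\to G$, where $E_0$ is a closed disc over $K$ and $x\in E_0(K)$. For a closed disc $E$ with $x\in E\subset E_0$, put $G_E=\rho(\pi_1(E,x))$. These groups decrease to $\{1\}$ as $E$ shrinks.

A closed subgroup of $G$ is {\it large} if it contains some $G_E$. A character $c$ of a large subgroup defines a germ $\omega_c$ at $x$. We fix a coordinate $z$ with $z(x)=0$ and put $w(c)=(\omega_c/dz)(x)$.

The tower is {\it non-degenerate} if $G$ is a curve group, no $G_E$ is abelian, and $w(c)\ne0$ for some $c$. Two towers $\rho,\rho'$ with group $G$, over fields $K,K'$, {\it have the same chain} if, for some open subgroup $U\subset G$, the groups $G_E$ contained in $U$ and the groups $G'_{E'}$ contained in $U$ form the same set.}
\end{Def}

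No relation between the radii of $E$ and $E'$ is assumed. When two towers are present, a prime refers to the second one.

\begin{Lem}\label{order}.--- Suppose that two non-degenerate towers have the same chain. Let $c,d$ be characters of large subgroups. Then $w(c)=0$ if and only if $w'(c)=0$, and $v(w(c))>v(w(d))$ if and only if $v(w'(c))>v(w'(d))$.
\end{Lem}

\Proof Let $E$ have large depth $u$, and write $c(G_E)=p^{k_c}\ZZ_p$. Then $k_c$ is the supremum of the integers $k$ for which $\exp(p^{-k}\log f_c)$ converges on $E$. If $w(c)\ne0$, it is the largest integer smaller than $u+v(w(c))-\frac1{p-1}$. If $w(c)=0$, then $k_c\ge2u-O(1)$.

So $w(c)\ne0$ if and only if $k_c-k_d$ is bounded above for every $d$. When $w(c)w(d)\ne0$, we have $v(w(c))\le v(w(d))$ if and only if $k_c\le k_d$ for all small $E$. Both conditions depend only on the chain. \Eproof

From now on we fix a character $e$ with $w(e)\ne0$, and consider only subgroups of its domain. Put $y=f_e$. We consider only discs $E$ on which $y-1$ is a coordinate. Let $y_n=y^{1/p^n}$, with $y_n(x)=1$. For a large subgroup $H$ put
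$$e(H)=p^{n(H)}\ZZ_p,\qquad H_n=H\cap e^{-1}(p^n\ZZ_p),\qquad e_n=e/p^n:H_n\to\ZZ_p .$$
Thus $\omega_{e_n}=d\log y_n$.

\begin{Def}.--- {\rm A {\it norm system} on $H$ is a sequence $\cc=(c_n)_{n\ge n(H)}$ of characters of the $H_n$ such that $\cor c_{n+1}=c_n$.}
\end{Def}

For example, ${\bf e}=(e_n)$ is a norm system. Norm systems can be conjugated by elements of $H$. By the double coset formula, they can also be restricted to smaller large subgroups. Section \ref{groups} gives the following.

\begin{Lem}\label{lift}.--- Let $G$ be a curve group, $H$ a large subgroup and $n=n(H)$. If $d\in H^1(H,\FF_p)$ satisfies $d\cup e_n=0$, there is a norm system on $H$ with $c_n\equiv d \bmod p$.
\end{Lem}

\subsection{Existence}\label{existence}

An open subgroup $N\subset G_E$ defines a $p$-cover $V_N\to E$ with a marked point above $x$. Let $L_N$ be the field of its boundary point. By Lemma \ref{shilov}, $\bigcup L_N$ is a Galois extension of $L_{G_E}$ with group $G_E$. We write $v_N$ for the valuation of forms on $L_N$.

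\begin{Lem}\label{root}.--- Let $c,d$ be characters of $N$, and suppose $\alpha=v_N(\omega_c)<1$. Then $N^c:=c^{-1}(p\ZZ_p)$ has index $p$, and $v_{N^c}(\omega_c/p)=\alpha/p$. If $d^c$ is a character of $N^c$ with $\cor d^c=d$, then
$$v\Big(\Big(\frac{\omega_{d^c}}{\omega_c/p}\Big)^p-\frac{\omega_d}{\omega_c}\Big)\ \ge\ 1-\Big(2-\frac1p\Big)\alpha+\min\big(0,v(\omega_d/\omega_c)\big).$$
\end{Lem}

\Proof The first two assertions follow from (\ref{modp}) and Proposition \ref{step} ii). Corestriction corresponds to the norm of Kummer generators, and $\cor(c/p)=c$. So the same proposition gives, modulo $p^\delta$,
$$A_1:=(\omega_{d^c}/dS)^p\equiv A:=\omega_d/dT,\qquad B_1:=(\omega_{c/p}/dS)^p\equiv B:=\omega_c/dT.$$
Now $v(B_1)=\alpha$ and $A_1/B_1-A/B=\big((A_1-A)+(A/B)(B-B_1)\big)/B_1$. \Eproof

We call a sequence $(a_n)$ in a valued field {\it almost integral} if $\liminf v(a_n)\ge0$, and we write
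$$a_n\sim b_n\quad\hbox{if}\quad \liminf v(a_n-b_n)>0 .$$
Almost integral sequences modulo $\sim$ form an $\FF_p$-algebra. Let $K^\flat$ be the tilt of $K$ ([Sc 1], \S3). Its elements are the sequences $a=(a^{(n)})$ in $K$ with $(a^{(n+1)})^p=a^{(n)}$, and $v(a)=v(a^{(0)})$. The map $a\mapsto(a^{(n)})$ is a ring homomorphism modulo $\sim$. Put $q=(\zeta_n)\in K^\flat$.

For $n\gg0$, the cover $V_n=V_{(G_E)_n}$ is a disc $v(y_n-1)\ge r/p^n$, where $r>0$ depends only on $E$. Choose $b\in K^\flat$ with $v(b)=r$ and write $y_n=1+b^{(n)}T_n$. Then $T_{n+1}^p\sim T_n$. Let $B_E$ be the disc $v(Y-1)\ge r$ over $K^\flat$, with $Y=1+bT$. For $\psi=\sum a_iT^i\in\OO(B_E)$ put
$$\psi^{(n)}=\sum a_i^{(n)}T_n^i\in\OO(V_n).$$
Then $v(\psi^{(n)})=v(\psi)/p^n$. Modulo $\sim$, the map $\psi\mapsto(\psi^{(n)})$ is an injective ring homomorphism. It carries $d/dT$ to $d/dT_n$, and evaluation at $Y$ to evaluation at $y_n=Y^{(n)}$.

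\begin{Lem}\label{limit}.--- Let $\psi_n\in\OO(V_n)$ satisfy $v(\psi_n)\ge-O(p^{-n})$ and $\psi_{n+1}^p\sim\psi_n$. Then $\psi_n\sim\psi^{(n)}$ for a unique $\psi\in\OO(B_E)$.
\end{Lem}

\Proof After multiplying by $\lambda^{(n)}$ for a suitable $\lambda\in K^\flat$, we may assume that $\psi_n=\sum a_{i,n}T_n^i$ is integral. There is $\varepsilon\in(0,1)$ such that $a_{i,n+1}^p\equiv a_{i,n}\bmod p^\varepsilon$ for all $i$ and all $n\gg0$. These sequences define elements $a_i\in\varprojlim\OO_K/p^\varepsilon=\OO_{K^\flat}$. For each large $n$, almost all $i$ satisfy $v(a_i)\ge\varepsilon p^n$. So $\psi=\sum a_iT^i$ lies in $\OO(B_E)$. \Eproof

Let $\cc$ be a norm system on an open subgroup $H$ of $G_E$. Put
$$\phi_{\cc,n}=\omega_{c_n}/d\log y_n\in\OO(V_{H_n}),\qquad\alpha_n=v_{H_n}(d\log y_n).$$
By Proposition \ref{step}, $\alpha_{n+1}\le\alpha_n-1+1/p$ if $\alpha_n\ge1$, and $\alpha_{n+1}=\alpha_n/p$ otherwise. Hence $\alpha_n=O(p^{-n})$, and Lemma \ref{root} gives
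\begin{equation}\label{coherent}
v(\phi_{\cc,n})\ge-O(p^{-n}),\qquad\phi_{\cc,n+1}^p\sim\phi_{\cc,n}.
\end{equation}
When $H=G_E$, Lemma \ref{limit} provides $\phi_\cc\in\OO(B_E)$ with $\phi_{\cc,n}\sim\phi_\cc^{(n)}$. We call it the {\it series of $\cc$}. Evaluating at points shows that it is compatible with shrinking $E$. So every norm system has a series, defined as a germ at $Y=1$. The map $\cc\mapsto\phi_\cc$ is additive, and $\phi_{\bf e}=1$. Since $gy_n=\zeta_n^{e(g)}y_n$, a norm system on $G_E$ satisfies
\begin{equation}\label{translate}
\phi_{g\cc}(Y)=\phi_\cc(q^{e(g)}Y)\qquad(g\in G_E).
\end{equation}

\subsection{Uniqueness}

\begin{Pro}\label{unique}.--- Let $G$ be any pro-$p$ group, and let $\cc$ be a norm system on an open subgroup $H$ of $G_E$.
\begin{enumerate}[i)]
\item $\phi_\cc=0$ if and only if $c_n\equiv0\bmod p$ for all $n$.
\item If $d\phi_\cc/dY=0$, then $\phi_\cc\in\FF_p$.
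\end{enumerate}
\end{Pro}

\Proof i) One implication is clear. Suppose $\phi_\cc=0$. For $n\ge n(H)$ the cosets of $H_n$ in $(G_E)_n$ have representatives $g_1=1,\dots,g_m\in\ker e$ that do not depend on $n$. By (\ref{coherent}), Lemma \ref{limit} applies to the norms $\psi_n=\prod_jg_j\phi_{\cc,n}$ and gives $\psi\in\OO(B_E)$. Above a smaller disc the first factor is $\sim0$, and the others are almost integral. So $\psi$ vanishes near $Y=1$, and hence $\psi=0$. As $v(\psi_n)=m\,v(\phi_{\cc,n})$, we get $\phi_{\cc,n}\sim0$ on all of $V_{H_n}$.

By (\ref{approx}) and (\ref{modp}), there is $\beta\in(0,1/p]$ such that, for $n\gg0$, the character $c_n \bmod p$ has a Kummer generator congruent to $1$ modulo $p^\beta$. By Proposition \ref{step} ii), its norm to level $n-j$ is congruent to $1$ modulo $p^{(j+1)\beta}$. Fix $j$ with $j\beta>p/(p-1)$. This norm is then a $p$-th power. So $c_{n-j}\equiv0$ for $n\gg0$, and by corestriction all $c_n\equiv0$.

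ii) We may assume $H=G_E$. Put $D=d/dT$ and $u=b\phi_\cc/Y$. Then $u^{(n)}\sim\omega_{c_n}/dT_n$, which is a logarithmic derivative modulo $p$. Hence $u$ satisfies Jacobson's identity $D^{p-1}u=-u^p$. If $D\phi_\cc=0$, this reads $-\phi_\cc\, b^p/Y^p=-\phi_\cc^p\,b^p/Y^p$. \Eproof

\begin{Cor}\label{nonconstant}.--- Suppose that two non-degenerate towers have the same chain. Then there is a norm system $\cc$ on some $G_E=G'_{E'}$ such that $d\phi_\cc/dY$ and $d\phi'_\cc/dY$ are both non-zero at $Y=1$.
\end{Cor}

\Proof Let $H=G_E=G'_{E'}$ and $n=n(H)$. The group $H$ is free of rank $\ge2$ or is a surface group of genus $\ge2$. So there is $d\in H^1(H,\FF_p)$, not a multiple of $e_n$, with $d\cup e_n=0$. Lift it by Lemma \ref{lift}. By Proposition \ref{unique}, both derivatives are non-zero functions. They have finitely many zeros on $B_E$ and $B'_{E'}$, which we avoid by (\ref{translate}). \Eproof

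\subsection{Specialization}

We fix two non-degenerate towers with the same chain, and compare the values of their series at $Y=1$.

\begin{Pro}\label{mult}.--- Let $\cc_1,\dots,\cc_r$ be norm systems, and let ${\cal P}\subset\FF_p[X_1,\dots,X_r]$ be a finite set. There exist an integer $k$ and, for $P\in\cal P$ and $n\gg0$, characters $d_{P,n}$ of large subgroups such that
$$\Big(\frac{w(d_{P,n})}{w(e_{n+k})}\Big)^{p^k}\sim P\big(\phi_{\cc_1}(1),\dots,\phi_{\cc_r}(1)\big)^{(n)},$$
and such that the same characters satisfy the same relation in the second tower.
\end{Pro}

\Proof
\begin{enumerate}[A.---]
\item {\it Preparation.} Choose $E$ such that the $\cc_i$ are defined on $G_E$. The group $G_E\cap\ker e$ is non-trivial. Shrink $E$ until this group becomes strictly smaller, and put $H=G_E=G'_{E'}$. Each $H_n$ has then been replaced by a proper subgroup, so the cup products of $e_n,c_{1,n},\dots,c_{r,n}$ vanish modulo $p$.

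By Lemma \ref{free}, after changing the $c_{i,n}$ by multiples of $p$, these characters factor through a free quotient $F_n$ of $H_n$. This does not change $\phi_{\cc_i,n}$ modulo $\sim$. All subgroups and characters below come from $F_n$, so the lifts $d^c$ of Lemma \ref{root} exist. We make the same choices for both towers.

By Proposition \ref{unique} i), an equality $\phi_{\cc_i}=\lambda\in\FF_p$ holds in one tower if and only if it holds in the other. We substitute $\lambda$ for $X_i$ in that case. So we may assume $\phi_{\cc_i},\phi'_{\cc_i}\notin\FF_p$.

Say that a finite set $\cal P$ is {\it realized} if there are an integer $k$, open subgroups $N_n\subset H_{n+k}$ and characters $d_{P,n}$ of $N_n$ such that, in both towers,
\begin{enumerate}[(a)]
\item $\alpha_n:=v_{N_n}(d\log y_{n+k})$ satisfies $\limsup\alpha_n\le1/4$;
\item $\eta_P:=\omega_{d_{P,n}}/d\log y_{n+k}$ satisfies $\eta_P^{p^k}\sim P(\phi_{\cc_1},\dots,\phi_{\cc_r})^{(n)}$ for $P\in\cal P$.
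\end{enumerate}
The $\eta_P$ are then almost integral. If $\cal P$ is realized, so is its $\FF_p$-span. The set of polynomials of degree $\le1$ is realized with $k=0$ and $N_n=H_n$. We now drop the index $n$ from $N_n$ and $d_{P,n}$.

\item {\it Taking a root.} Suppose that (b) holds and that $\limsup\alpha_n\le\frac5{4p}$. Note that $(2-\frac1p)\frac5{4p}<1$ for every prime $p$. Apply Lemma \ref{root} with $c=e_{n+k}$. The group $N^c$ and the characters $d_P^c$ satisfy (b) with $k+1$ in place of $k$, and $\alpha_n$ is divided by $p$.

\item {\it Multiplying.} Let $\cal P$ be realized and contain $R=X_i+\lambda$, with $\lambda\in\FF_p$. We claim that ${\cal P}\cup R^{p-1}{\cal P}$ is realized.

Put $c=e_{n+k}$ and $c^*=d_R$. Since $\phi_{\cc_i}+\lambda\ne0$, condition (b) gives $v(\eta_R)\to0$. So $v_N(\omega_{c^*})=\alpha_n+o(1)$, and Lemma \ref{root} applies to $c^*$ as well as to $c$. Let $M=N^c\cap N^{c^*}$. On $V_M$ we have $\omega_c/p=d\log y_{n+k+1}$ and $\omega_{c^*}=\eta_R\,\omega_c$, hence
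$$\Big(\frac{\omega_{d_P^c}}{\omega_c/p}\Big)^p\sim\eta_P,\qquad
\Big(\frac{\omega_{d_P^{c^*}}}{\omega_c/p}\Big)^p=\eta_R^p\Big(\frac{\omega_{d_P^{c^*}}}{\omega_{c^*}/p}\Big)^p\sim\eta_R^{p-1}\eta_P .$$
Thus the restrictions of $d_P^c$ and $d_P^{c^*}$ to $M$ satisfy (b) for $P$ and $R^{p-1}P$, with $k+1$ in place of $k$.

It remains to restore (a). We have $v_{N^c}(\omega_{c^*})=1+\alpha_n/p+o(1)$. By (\ref{modp}) and the two cases of Proposition \ref{step}, $\delta(L_M/L_{N^c})\le1/p+o(1)$. Therefore
$$\limsup v_M(\omega_c/p)\le\limsup\frac{\alpha_n+1}p\le\frac5{4p}.$$
Two applications of step B bring this below $1/4$, which proves the claim.

\item {\it Conclusion.} The variable $X_i$ is a linear combination of the $(X_i+\lambda)^{p-1}$. This is clear for $p=2$, and for odd $p$ we have $X_i=\sum_\lambda\lambda(X_i+\lambda)^{p-1}$. By step C and induction on the degree, every finite set of polynomials is realized. By Lemma \ref{shilov}, the relation (b) may be evaluated at the marked point. \Eproof
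\end{enumerate}

\begin{Cor}\label{tau}.--- Let ${\cal F}\subset K^\flat$ be the field generated by all the values $\phi_\cc(1)$, and define ${\cal F}'$ likewise. There are an isomorphism $\tau:{\cal F}\to{\cal F}'$ and a real number $\kappa>0$ such that $\tau(\phi_\cc(1))=\phi'_\cc(1)$ for all $\cc$, and $v\circ\tau=\kappa v$.
\end{Cor}

\Proof For a polynomial $P$ over $\FF_p$, let $a_P$ and $a'_P$ be its values at the $\phi_\cc(1)$ and at the $\phi'_\cc(1)$. A sequence $\sim a^{(n)}$ has valuation $v(a)/p^n$ for $n\gg0$ if $a\ne0$. If $a=0$, its valuation stays above a positive constant for $n\gg0$. So Proposition \ref{mult} and Lemma \ref{order} give
$$v(a_P)>v(a_Q)\ \Longrightarrow\ a'_P=0\ \hbox{ or }\ v(a'_P)>v(a'_Q).$$
By Corollary \ref{nonconstant} and (\ref{translate}), there is $R$ with $0<v(a_R)<\infty$. Comparing $R$ with $1$ gives $v(a'_R)>0$. If $a_P=0$, comparing $P$ with all powers of $R$ gives $a'_P=0$. By symmetry, $a_P\mapsto a'_P$ is an isomorphism of rings that preserves the order of valuations. \Eproof

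\section{Series and stable reduction}

\subsection{The chain determines the tower}

\begin{The}\label{local}.--- Let $\rho$ and $\rho'$ be non-degenerate towers over $K$ and $K'$ with the same chain. There exist a complete algebraically closed field $\KK$, isometric embeddings of $K$ and $K'$ into $\KK$, and an isomorphism over $\KK$ between small pointed discs $(E,x)$ and $(E',x')$, under which $\rho=\rho'$.
\end{The}

\Proof
\begin{enumerate}[A.---]
\item {\it We recover $q$.} Extend $\tau$ to an isomorphism $\Omega\to\Omega'$ between the completed algebraic closures of ${\cal F}$ in $K^\flat$ and of ${\cal F}'$ in $K'^\flat$. By (\ref{translate}), every norm system satisfies
\begin{equation}\label{values}
\phi_\cc(q^a)\in\Omega\quad\hbox{and}\quad\tau(\phi_\cc(q^a))=\phi'_\cc(q'^a)\qquad\hbox{for $a\in\ZZ_p$ near $0$}.
\end{equation}
Take $\cc$ as in Corollary \ref{nonconstant}, and put $F(Z)=\phi_\cc(1+Z)-\phi_\cc(1)=\sum_{i\ge1}a_iZ^i$. Since $a_1\ne0$, there is a convergent series $h(Z)=\sum_{j\ge1}b_jZ^{pj}$, with $b_1\ne0$, such that
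\begin{equation}\label{bottcher}
h(F(Z))=F(Z^p).
\end{equation}
Let $t=q-1$. For $l\gg0$ the elements $u_l=F(t^{p^l})$ are non-zero and lie in $\Omega$. They tend to $0$, and $h(u_l)=u_{l+1}$.

A convergent series $g$ with all $g(u_l)\in\Omega$ has its coefficients in $\Omega$. Indeed $g(0)=\lim g(u_l)$, and one repeats the argument with $(g-g(0))/Z$. Hence $b_j\in\Omega$. The coefficient of $Z^{pi}$ in (\ref{bottcher}) shows that $a_i-b_1a_i^p$ is a polynomial in $a_1,\dots,a_{i-1}$ and the $b_j$. As $\Omega$ is algebraically closed, all the $a_i$ lie in $\Omega$. So $t^{p^l}=F^{-1}(u_l)\in\Omega$, and $q\in\Omega$.

Define $F'$ in the same way for the second tower, and put $\epsilon=F'^{-1}\circ F^\tau$. By (\ref{values}),
$$\epsilon(\tau(q)^a-1)=q'^a-1\qquad\hbox{for $a$ near $0$}.$$
By the identity theorem, applied to one variable at a time, $\epsilon$ is an automorphism of the formal multiplicative group. In characteristic $p$ this means that $\epsilon(Z)=(1+Z)^u-1$ for some $u\in\ZZ_p^*$. Thus $\tau(q)^u=q'$. In particular $\kappa=1$.

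\item {\it We return to characteristic $0$.} The fields $\Omega$ and $\Omega'$ contain $q$ and $q'$, hence the tilts of the completed cyclotomic fields. On these subfields $\tau$ is the tilt of $\zeta_n\mapsto\zeta_n'^{1/u}$. By the tilting equivalence ([Sc 1], Theorem 5.2), $\tau$ is the tilt of an isometry $\sigma$ between closed subfields of $K$ and $K'$. Choose $\KK$ and embeddings of $K,K'$ that identify these subfields by $\sigma$, and extend both towers to $\KK$.

Now $q'=q^u$, and (\ref{values}) gives $\phi_\cc(Y)=\phi'_\cc(Y^u)$ for every $\cc$. From here on we use $(\zeta_n)$ for the second tower as well. This replaces $y'$ by $y'^{1/u}$ and leaves ratios of forms unchanged. We then have $\phi_\cc=\phi'_\cc$ for every $\cc$. Identify the two discs by $y=y'$. We obtain two homomorphisms $\rho,\rho':\pi_1(E,x)\to G$ with $e\rho=e\rho'$.

\item {\it The two homomorphisms are equal.} Consider the tower $(\rho,\rho')$ with group $G\times G$, and let $\Pi$ be the image of $\pi_1(E,x)$. Let $(g,g')\in\Pi$ with $e(g)\ne0$, and let $J\subset G$ be the closed subgroup generated by $g$ and $g'$. It has at most two generators, so it is free.

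Let $d\in H^1(J,\FF_p)$. Since $H^2(J,\FF_p)=0$, there is an open subgroup $H\supset J$ of the domain of $e$ such that $e(H)=e(J)$, the class $d$ extends to $H$, and $d\cup e_{n(H)}=0$ on $H$. Lift $d$ to a norm system $\cc$ by Lemma \ref{lift}. Then ${\rm pr}_1^*\cc-{\rm pr}_2^*\cc$ is a norm system on the open subgroup $\Pi\cap(H\times H)$ of $\Pi$. It begins at level $n(H)$, and its series is $\phi_\cc-\phi'_\cc=0$. By Proposition \ref{unique} i), $d(g)=d(g')$.

So $g$ and $g'$ agree modulo the Frattini subgroup of $J$, and $J$ is generated by $g$. Then $e$ is injective on $J$, and $g=g'$. Pairs with $e(g)\ne0$ are dense in $\Pi$, so $\rho=\rho'$. \Eproof
\end{enumerate}

\subsection{The chain determines the curve}

Let $X/K$ be a hyperbolic curve, and let $\tilde x\in\tilde X(K)$ lie above $x$. This defines a tower with group $\pi$, in which $G_E$ is the stabilizer of the component of $\tilde x$ above $E$.

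This tower is non-degenerate. Indeed, choose $N$ such that $\bar X_N$ has genus $\ge2$. By (HT), some $\omega_c$ does not vanish at the image of $\tilde x$. Moreover two such forms are linearly independent, so the corresponding characters stay independent on every small $G_E$. Thus $G_E$ is not procyclic. Being free or a surface group, it is not abelian.

\begin{The}\label{global}.--- Let $X/K$ and $X'/K'$ be hyperbolic curves, with points $\tilde x\in\tilde X(K)$ and $\tilde x'\in\tilde X'(K')$. Let $\theta:\pi\to\pi'$ be an isomorphism under which the two towers have the same chain. Then there are isometric embeddings of $K$ and $K'$ into a complete algebraically closed field $\KK$, and a $\theta$-equivariant isomorphism $\tilde X_\KK\to\tilde X'_\KK$ that sends $\tilde x$ to $\tilde x'$.

If $X$ and $X'$ come from curves over $\CC_p$, this isomorphism comes from a $\sigma$-semilinear isomorphism over $\CC_p$, for some $\sigma\in\Gal(\overline\QQ_p/\QQ_p)$.
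\end{The}

\Proof Identify $\pi$ with $\pi'$ and apply Theorem \ref{local}. The function fields $\KK(X_N)$ and $\KK(X'_N)$ then lie in one field of meromorphic germs, and $\omega_c=\omega'_c$ for every character $c$ of $N$.

Let $N$ be normal and small. Then $\bar X_N$ has genus $\ge2$. It is not hyperelliptic, because a $p$-group acting faithfully on a hyperelliptic curve has derived length at most $3$, while $\pi$ is not solvable. By (HT), $\KK(X_N)$ is generated by the ratios $\omega_c/\omega_d$. The same holds for $X'_N$, so the two fields are equal. The two actions of $\pi$ agree, since $g(\omega_c/\omega_d)=\omega_{gc}/\omega_{gd}$. The cusps correspond, since they are the places that ramify in the tower. This proves the first assertion.

For the second, both copies of $\CC_p$ in $\KK$ are the closure of $\overline\QQ_p$, so they differ by some $\sigma$. The isomorphisms descend because the scheme of isomorphisms between two hyperbolic curves is finite. \Eproof

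For curves over $\CC_p$, we call $\theta$ {\it geometric} if it is induced by such a semilinear isomorphism $\tilde X\to\tilde X'$.

\subsection{Stable reduction}

Recall that a point of type 2 and positive genus always corresponds to a component of the stable reduction.

\begin{The}\label{rns}.--- Let $X$ be a hyperbolic curve over $\CC_p$.
\begin{enumerate}[i)]
\item For every closed disc $D\subset X^\an$, some Galois $p$-cover of $X$ has a point of type 2 and positive genus above $D$.
\item Every point of type 2 of $X^\an$ lies below a component of the stable reduction of some Galois $p$-cover of $X$.
\end{enumerate}
\end{The}

\Proof i) Suppose not. Let $\tilde D$ be a component of the preimage of $D$ in $\tilde X$. By Lemma \ref{genus0} and induction on the degree, its image in every Galois $p$-cover is a closed disc. By Lemma \ref{herbrand}, for $\tilde x\in\tilde D(\CC_p)$ the group $G_E$ depends only on the depth of $E$ in $D$, and not on $\tilde x$. So any two points $\tilde x,\tilde x'$ of $\tilde D(\CC_p)$ define towers with the same chain.

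By (HT) there is a non-constant ratio $\psi=\omega_c/\omega_d$ on some $X_N$. By Theorem \ref{local}, $\psi(\tilde x)$ and $\psi(\tilde x')$ have the same image under two isometric embeddings of $\CC_p$. So one is algebraic over $\QQ_p$ if and only if the other is. But the values of $\psi$ on $\tilde D$ contain a disc of $\CC_p$, and a disc contains both algebraic and transcendental elements. This is a contradiction.

ii) We follow [Lep 1], \S2. Given $\xi$, choose closed discs in three different open discs attached at $\xi$. By i), a single Galois $p$-cover has points of positive genus above all three. Its skeleton is connected and is the full preimage of its image in $X^\an$. It therefore has at least three branches at each point above $\xi$, and such a point is a vertex. \Eproof

For $N$ open and normal in $\pi$, let $\Gamma_N\subset\bar X_N^\an$ be the skeleton of the stable pointed model. This is the dual graph of the stable reduction, with one closed leg for each cusp. We regard it only as a topological space with an action of $\pi$. For $M\subset N$ the cover extends to the stable models (cf. [Li-Lo]), and $\Gamma_M$ contains the preimage of $\Gamma_N$. Projection followed by retraction gives a transition map $\Gamma_M\to\Gamma_N$.

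\begin{The}\label{graphs}.--- Let $X,X'$ be hyperbolic curves over $\CC_p$. An isomorphism $\theta:\pi\to\pi'$ is geometric if and only if there are $\theta$-equivariant homeomorphisms $\Gamma_N\to\Gamma'_{\theta(N)}$ compatible with the transition maps.
\end{The}

\Proof The condition is clearly necessary. For the converse, the retractions define a continuous surjection of compact spaces $\varprojlim\bar X_N^\an\to\varprojlim\Gamma_N$. We claim that it is injective. Two distinct points of $\bar X_N^\an$ have distinct retractions onto a graph spanned by $\Gamma_N$ and finitely many points of type 2. By Theorem \ref{rns}, this graph lies in the image $\Delta$ of some $\Gamma_M$. Since $\Gamma_M$ is the preimage of $\Delta$, the retractions onto $\Gamma_M$ and $\Delta$ commute with the projection. This proves the claim.

We thus get a $\theta$-equivariant homeomorphism $h:\varprojlim\bar X_N^\an\to\varprojlim\bar X_{\theta(N)}'^{\,\an}$, which induces a homeomorphism of the base curves. Let $\tilde x\in\tilde X(\CC_p)$ lie above $x$. Then $x$ has a single branch, so $h(x)$ is of type 1 or 4. The stabilizer of $h(\tilde x)$ is trivial. This excludes cusps. It also excludes type 4, because a character with $\omega_c\ne0$ is non-trivial on the decomposition group of any point of type 4 ([Lep 2], Proposition 4.2). So $h(x)\in X'(\CC_p)$.

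The points of type 2 are the branch points, so $h$ preserves them. Hence $h$ maps the small closed discs around $x$ onto those around $h(x)$. The two towers have the same chain, and Theorem \ref{global} applies. \Eproof

\subsection{The different}

Let $\xi\in X^\an$ be a point of type 2, for instance the generic point of the special fibre of a smooth model. Let $\tilde\xi=(\xi_N)$ be a lift to $\tilde X$. For every open subgroup $N\subset\pi$, put $\delta(N)=\delta({\cal H}(\xi_N)/{\cal H}(\xi))$.

\begin{The}\label{different}.--- Let $(X,\tilde\xi)$ and $(X',\tilde\xi')$ be as above, over $\CC_p$. Let $\theta:\pi\to\pi'$ be an isomorphism with $\delta'(\theta(N))=\delta(N)$ for every open $N\subset\pi$. Then $\theta$ is induced by a semilinear isomorphism $\tilde X\to\tilde X'$ that sends $\tilde\xi$ to $\tilde\xi'$.
\end{The}

\Proof Let $N$ be normal. Let $I_N\subset\pi/N$ be the inertia group of $\xi_N$, and let $S\in\CC_p(X_N)$ be a parameter at $\xi_N$. Put $i_N(g)=v(gS-S)$ for $g\in I_N$, and $i_N(g)=0$ otherwise. By (\ref{diff}), $i_N(g)$ depends only on the subgroup generated by $g$, and
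$$\delta(N)-\delta(H)=\sum_{1\ne g\in H/N}i_N(g)\qquad(N\subset H\subset\pi).$$
By induction on the order of $g$, the function $\delta$ determines $i_N$. So $\theta$ preserves all the functions $i_N$.

Let $K$ be the completed algebraic closure of ${\cal H}(\xi)$. Then $\tilde\xi$ defines a point $\tilde x=(x_N)$ of $\tilde X(K)$. In a semistable model having $\xi_N$ as a vertex, $x_N$ specializes to a geometric generic point of the corresponding component. Its formal fibre $U_N$ over $K$ is an open disc with coordinate $S-S(x_N)$ and stabilizer $I_N$. The quotient $U_N/I_N$ is the corresponding disc $U\subset X_K^\an$. Every point of $U_N$ lies above $\xi_N$, so $v(gS-S)=i_N(g)$ on $U_N$ for $g\in I_N$.

By Lemma \ref{herbrand}, the functions $i_N$ determine $G_E$ for each depth of $E$ in $U$. The same holds for $X'$, and both value groups are $\QQ$. So the towers at $\tilde x$ and $\tilde x'$ have the same chain. Apply Theorem \ref{global}. The resulting isomorphism sends $\tilde x$ to $\tilde x'$, hence $\tilde\xi$ to $\tilde\xi'$. \Eproof

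\section{Examples}

\subsection{Equidistant branch locus}

Let $X=\PP^1-B$ over $\CC_p$, where $B=\{\infty,x_1,\dots,x_m\}$, $m\ge2$, and the $x_i$ are integral with distinct residues. This is the setting of [Le] and [Ma]. Let $\xi$ be the Gauss point. The functions $z-\bar x_i$ are independent modulo $p$-th powers, so $\xi$ has a unique lift to $\tilde X$.

A $p$-cyclic cover $Z^p=\prod(z-x_i)^{e_i}$ always has different $1$ at $\xi$. Its new components lie above the finitely many residue classes where $\sum e_i\,dz/(z-\bar x_i)$ vanishes. So at the first level the differents say nothing about the position of $B$, and the new components are confined to a few residue classes. In the whole tower, the differents determine $B$ up to $PGL_2$ and Galois conjugation (Theorem \ref{different}), and new components appear above every disc (Theorem \ref{rns}).

For $B=\{0,1,\infty\}$ the group $\pi$ is free of rank $2$. Theorem \ref{different} says that the image of $\Gal(\overline\QQ_p/\QQ_p)\times S_3$ in ${\rm Out}(\pi)$ is exactly the stabilizer of the function $N\mapsto\delta(N)$.

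\subsection{Limits of the results}

The tower must be non-abelian for the proof of Theorem \ref{rns} to work: the $\ZZ_p$-tower $(V_n)$ of \S\ref{existence} consists of discs.

Theorem \ref{rns} does not extend to all fields $K$. If $X$ comes from $\CC_p$, every $p$-cover of $X_K$ is a union of discs above the disc $U$ used in the proof of Theorem \ref{different}.

Finally, the proof of Theorem \ref{rns} is by contradiction. It gives no bound for the degree of the cover in terms of the disc.

\end{document}
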